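\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sV}{\mathsf V}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Tr}{Tr}

\title{Dynamical Freezing in the Spherical $p$-Spin Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

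\begin{document}
\maketitle

\begin{abstract}
We study the Langevin dynamics of the spherical pure $p$-spin glass in equilibrium. The temperature is any fixed fraction of the critical one, and $p$ is a sufficiently large constant. We prove that, as the number $N$ of spins diverges, the system hops between its deepest wells as a K-process with weights: it leaves a well after an exponential time and picks the next one independently of the past, with probability proportional to its capacity. The approximation holds on all timescales simultaneously. Up to factors $\rme^{O(\sqrt N)}$, the deepest wells share one exit time. This time obeys an Arrhenius law whose barrier is, to leading order in $p$, the ground state energy. To our knowledge, this is the first derivation of a K-process from the Langevin dynamics of a mean-field spin glass.
\end{abstract}

\section{Introduction}

\subsection{Setup and main results}

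Let $S_N$ be the sphere of radius $\sqrt N$ in $\bbR^N$, let $\mu$ be its uniform probability measure, and write $R(x,y):=\langle x,y\rangle/N$ for the overlap. For an integer $p\ge3$ and i.i.d.\ standard Gaussian couplings $J$, the pure $p$-spin Hamiltonian is
\begin{equation}
H(x):=N^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^N J_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},
\qquad \bbE H(x)H(y)=NR(x,y)^p .
\end{equation}
For $\beta>0$ put $Z(A):=\int_A\rme^{\beta H}\rmd\mu$ and $Z:=Z(S_N)$. The Gibbs measure is $G:=Z(\cdot)/Z$, so deep wells are high peaks of $H$. Conditionally on $H$, let $X=(X(t):t\ge0)$ be the Langevin diffusion on $S_N$, with generator
\begin{equation}
\cL:=\Delta+\beta\,\nabla H\cdot\nabla ,
\end{equation}
started from its reversible measure $G$. The static glass transition \cite{CS} occurs at an inverse temperature which is asymptotic to $\sqrt{\log p}$ for large $p$. We therefore parametrize the glassy phase by
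\begin{equation}
\beta=b\lambda,\qquad \lambda:=\sqrt{\log p},\qquad b>1 .
\end{equation}
Both $p$ and $\beta$ stay fixed as $N\to\infty$. When $p$ is even, $H$ is an even function. In that case we identify $x$ with $-x$ and consider only even functions on $S_N$.

The process which will approximate $X$ has two ingredients. The first is a Markov chain. Given positive numbers $(w_i,c_i)_{i=1}^M$, the \emph{$M$-state K-process with weights} holds at state $i$ for an exponential time of mean
\begin{equation}
\tau_i:=w_i/c_i
\end{equation}
and then moves to a state $j$, possibly $i$ itself, chosen with probability $c_j/\sum_{k\le M}c_k$. It is reversible for $(w_i)$, and we always start it from equilibrium.

The second ingredient is the trapping landscape. Set $D(x,y):=p(1-R(x,y))$ if $p$ is odd and $D(x,y):=p(1-|R(x,y)|)$ if $p$ is even. Let
\begin{equation}
B(x,s):=\{y:D(x,y)\le s\},\qquad C_x:=B\big(x,1/(4\beta)\big),
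\end{equation}
and let $\pi_x(f)$ be the $\mu$-average of $f$ over $C_x$. List the critical points of $H$ as $\sigma_1,\sigma_2,\dots$ by decreasing value, and call $C_i:=C_{\sigma_i}$ the $i$-th \emph{well}. Its \emph{weight} and \emph{capacity} are
\begin{equation}\label{e:cap}
w_i:=G(C_i),\qquad
c_i:=\inf\Big\{\int|\nabla f|^2\rmd G:\ f\text{ smooth},\ \pi_{\sigma_i}(f)=1,\ \med f=0\Big\},
\end{equation}
where $\med f$ is the median of $f$ under $\mu$. Thus $c_i$ is the effective conductance between the well and the bulk of the sphere.

Conditionally on $H$, let $K^M$ be the $M$-state K-process with the parameters \eqref{e:cap}. Let $I^M(x)$ be the least $i\le M$ with $x\in C_i$, and $I^M(x):=\infty$ if there is none. We write $\mathrm{Law}_H$ for conditional laws given $H$.

\begin{mainthm}\label{t:A}
For every $b>1$ there is $p_0(b)$ such that the following holds for $p\ge p_0(b)$ and $\beta=b\sqrt{\log p}$. For all $k\ge1$ and $\eps>0$,
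\begin{equation}
\lim_{M\to\infty}\limsup_{N\to\infty}\bbP\bigg(\sup_{t_1,\dots,t_k\ge0}
\Big\|\mathrm{Law}_H\big(I^M(X(t_j))\big)_{j=1}^k-\mathrm{Law}_H\big(K^M(t_j)\big)_{j=1}^k\Big\|_{\rm TV}>\eps\bigg)=0 .
\end{equation}
\end{mainthm}

The supremum lets the times depend on $N$ and on $H$ in any way. The next theorem locates the times at which the hopping takes place. Let $E_0=E_0(p)$ be the limit of $\max H/N$.

\begin{mainthm}\label{t:B}
For every $b>1$ and $\eta>0$ there is $p_0(b,\eta)$ such that, for $p\ge p_0(b,\eta)$ and $\beta=b\sqrt{\log p}$, there is a deterministic sequence $t_N$ with
\begin{equation}
(1-\eta)\beta E_0\le\frac{\log t_N}{N}\le(1+\eta)\beta E_0\qquad\text{for all large }N,
\end{equation}
for which $N^{-1/2}\log(\tau_i/t_N)$ is tight for each $i\ge1$.
\end{mainthm}

\subsection{Interpreting the limiting process}

\subsubsection{The K-process with weights}
With $c_i\equiv1$, the chain $K^M$ is the finite truncation of the K-process of Fontes and Mathieu \cite{FM}, called a pre K-process in \cite{CGL}. Unequal $c_i$ were introduced by Fontes and Peixoto \cite{FP}. The Dirichlet form of $K^M$ with respect to $(w_i)$ is
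\begin{equation}\label{e:star}
\mathbf E(v)=\min_{\bar v\in\bbR}\sum_{i\le M}c_i(v_i-\bar v)^2 .
\end{equation}
This is the energy of a star network, whose center plays the role of the fictitious state $\infty$. A landscape with deep, well separated wells could a priori reduce to any electrical network. The main content of Theorem~\ref{t:A} is that here the network is a star. The system forgets which well it came from before it finds another one.

\subsubsection{The timescale}
Let $\omega_N\to\infty$. By Theorems~\ref{t:A} and~\ref{t:B}, at time $t_N\rme^{-\omega_N\sqrt N}$ the system is still found in its initial well. By \eqref{e:star}, the relaxation time of $K^M$ is at most $\max_i\tau_i$, so at time $t_N\rme^{\omega_N\sqrt N}$ the occupied well is asymptotically independent of the initial one. The exponent $\beta E_0$ says that, for large $p$, leaving a well costs its full depth. This is the basic postulate of Bouchaud's trap model \cite{Bou}.

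\subsubsection{What is not proved}
We do not identify the law of the capacities. In particular we do not decide whether the ratios $c_i/c_j$ are tight, so the hopping may take place on one timescale or on several inside the window of Theorem~\ref{t:B}. Theorem~\ref{t:A} holds in either case. The proof does not cover small $p$, or initial conditions far from equilibrium.

\subsection{Motivation and related work}

\subsubsection{K-processes in glassy systems}
The K-process is known to govern the equilibrium behavior of trap models on the complete graph \cite{FM}, on the hypercube, where this includes the random energy model \cite{FL}, and on a wide class of other graphs \cite{JLT}. A hierarchical version appears for the generalized random energy model \cite{FG}. Cortines, Gold and Louidor \cite{CGL} obtained it in a logarithmically correlated landscape, the planar discrete Gaussian free field, and put it forward as a universal description of spin glasses at equilibrium in their glassy phase. Theorem~\ref{t:A} confirms this picture, in its weighted form, for one of the standard mean-field models.

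The dynamics in all these works is of random hopping type: the landscape acts through the holding times. The same holds for the aging results in \cite{BBC,BG}, on the $p$-spin model, and in \cite{CLMS}, on the free field. Metropolis dynamics, which also steers the trajectory, has been shown to age in the random energy model \cite{CW,Ga}, whose energies are independent. Here the landscape is correlated and it steers the trajectory.

\subsubsection{The spherical $p$-spin model}
The deep critical points of $H$ are understood through the work of Auffinger, Ben Arous and \v Cern\'y \cite{ABC}, Subag \cite{Su1}, and Subag and Zeitouni \cite{SZ}. For $\beta$ large enough depending on $p$, Subag \cite{Su2} proved that $G$ concentrates on bands around the deepest of them. For the Langevin dynamics, the spectral gap is exponentially small at low temperature \cite{GJ}, bands around deep critical points are metastable \cite{BJ}, and the evolution from such bands is known on bounded time intervals \cite{DS}. These results do not describe what happens after a well is left. That question has been studied in physics by instanton methods \cite{LI,RBC}.

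\subsection{Heuristics and outline}

\subsubsection{Why the network is a star}
Think of $\rme^{\beta H}$ as a conductivity. To leading order in $p$, the resistance between a well and the bulk is $p^{N/2}$, the inverse volume of a cell on which $H$ is strongly correlated. The bulk itself has a much smaller resistance. This does not yet give a star, since two wells could be linked by a high ridge that hardly communicates with the bulk. Nor can a well be treated as a local defect: a well at $\sigma$ changes the field at $y$ by an amount of order $NR(y,\sigma)^p$, all over the sphere.

We exclude such links without finding the escape routes. Start from an unconditioned field $H'$ and drive a current from some point to the bulk. Then plant a well at a uniformly chosen $\sigma$. Whatever the current looks like, it was fixed before $\sigma$ was chosen. Its energy is therefore dissipated where $|R(\cdot,\sigma)|$ is of order $N^{-1/2}$, and there the planting changes the field by $o(1)$. For the same reason its potential is close to the bulk value near $\sigma$. So the old current is still almost the right one, and it is orthogonal to the current coming from $\sigma$.

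The error in this argument is only polynomially small. We thus need to compare true wells with planted ones at bounded cost, and this is what \cite{SZ} provides.

\subsubsection{Outline of the paper}
Section~\ref{s:plant} sets up the comparison with a planted well, following \cite{SZ,Su2}. Section~\ref{s:land} shows that the deepest wells carry the Gibbs measure. The strategy there is that of \cite{Su2}, whose theorem does not cover our temperatures. Section~\ref{s:bulk} estimates the resistance from a well to the bulk. It uses canonical paths, as \cite{FIKP,CW} do for the random energy model. Section~\ref{s:orth} contains the averaging argument just described, which is the main new step. Section~\ref{s:final} passes from resistances to the dynamics through resolvents, in the spirit of \cite{LMS}. Appendix~\ref{s:app} collects standard estimates on the sphere.

Throughout, $b>1$ is fixed, $p$ is large depending on $b$, and $N$ is large depending on $p$. We write $o_p(1)$ for a quantity which is arbitrarily small when $p$ and then $N$ are large, and $o(1)$ for one that vanishes as $N\to\infty$. Constants $C,c$ do not depend on $N$. They may depend on $p$ and $b$ unless they are called absolute. ``W.h.p.'' means with probability $1-o(1)$.

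\section{From Deep Critical Points to a Planted Well}\label{s:plant}

This section reduces statements about the wells $C_i$ to statements about a Gaussian field with one prescribed critical point. We use the following known facts.

\begin{theorem}[\cite{ABC,Su1,SZ,Su2}]\label{t:known}
Let $p\ge3$. There is a sequence $m_N$ with $m_N/N\to E_0(p)$ such that:
\begin{enumerate}
\item[(i)] For each $i$, $H(\sigma_i)-m_N$ is tight. For each $L$, the number of critical points with $H\ge m_N-L$ is tight.
\item[(ii)] The mean density $\rho_N(u)$ of critical values is bounded on $[m_N-L,m_N+L]$, uniformly in $N$.
\item[(iii)] For $i\ne j$, $R(\sigma_i,\sigma_j)\to0$ in probability.
\end{enumerate}
Moreover, $E_0(p)/\sqrt{\log p}\to1$ as $p\to\infty$.
\end{theorem}

Items (i) and (ii) are part of the convergence in \cite{SZ} of the extremal process, of its intensity and of the ground state. Item (iii) is derived in \cite{Su2} from \cite{Su1}. The last claim holds because $E_0$ is the zero of the complexity computed in \cite{ABC}, which equals $\frac12\log p-\frac12E^2+O(\log E)$ for $E\ge3$, uniformly in $p$.

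\subsection{The planted field}

Let $H'$ be a copy of $H$, let $\sigma\in S_N$ and $u\in\bbR$, and abbreviate $R=R(y,\sigma)$. Define
\begin{equation}\label{e:plant}
H^{\sigma,u}:=H'+\Phi,\qquad
\Phi(y):=\big(u-H'(\sigma)\big)R^p-R^{p-1}\langle\nabla H'(\sigma),y\rangle ,
\end{equation}
where $\nabla$ is the spherical gradient. By Gaussian regression, $H^{\sigma,u}$ has the law of $H$ given $H(\sigma)=u$ and $\nabla H(\sigma)=0$. Its mean is $uR^p$, and the centered field $H^\circ:=H^{\sigma,u}-uR^p$ does not depend on $u$.

Suppose that $y,y'$ have overlaps $q,q'\ge0$ with $\sigma$. Let $t$ be the cosine of the angle between their components orthogonal to $\sigma$, and put $v:=t\sqrt{(1-q^2)(1-q'^2)}$. The covariance of $H^\circ$ is
\begin{equation}\label{e:cov}
\Gamma(y,y')=N\big[(qq'+v)^p-(qq')^p-p(qq')^{p-1}v\big].
\end{equation}
Taylor's formula and $1-q^2\le2(1-q)$ give
\begin{equation}\label{e:covbd}
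|\Gamma(y,y')|\le2N\,D(\sigma,y)\,D(\sigma,y')\,t^2 .
\end{equation}

The Hessian of $H^{\sigma,u}$ at $\sigma$ is $\sqrt{p(p-1)(N-1)/N}\,(\sM-s_u)$. Here $\sM$ is a GOE matrix of size $N-1$ with off-diagonal variance $1/(N-1)$, and $s_u:=u\sqrt{p/(p-1)}/\sqrt{N(N-1)}$. Let $F(H,\sigma)\ge0$ be measurable and invariant under simultaneous rotations of $H$ and $\sigma$. The Kac--Rice formula \cite{ABC,AW} reads
\begin{equation}\label{e:KR}
\bbE\sum_{\sigma\text{ critical}}F(H,\sigma)=\int\rho_N(u)\,
\frac{\bbE\big[|\det(s_u-\sM)|\,F(H^{\sigma,u},\sigma)\big]}{\bbE|\det(s_u-\sM)|}\,\rmd u ,
\end{equation}
and $\rho_N(u)$ is proportional to $\rme^{-u^2/(2N)}\bbE|\det(s_u-\sM)|$.

\subsection{Removing the determinant}

\begin{prop}\label{p:palm}
The following bounds hold.
\begin{enumerate}
\item[(a)] Suppose that a rotation invariant property of $(H^{\sigma,u},\sigma)$ fails with probability at most $\eps$, for all $u\in[m_N-L,m_N+L]$. Then the probability that it fails for $H$ at some critical point with value in this window is at most $C_L\sqrt\eps$.
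\item[(b)] If $A_\sigma=\{y:D(\sigma,y)\in\mathcal D\}$ for an interval $\mathcal D$, and $\mathcal I\subset[5N,\infty)$ is an interval, then
\[
\bbE\sum_{\sigma\text{ critical},\ H(\sigma)\in\mathcal I}Z(A_\sigma)\le C\int_{\mathcal I}\rho_N(u)\int_{A_\sigma}\bbE\,\rme^{\beta H^{\sigma,u}}\rmd\mu\,\rmd u .
\]
\item[(c)] For $0\le t\le m_N-5N$ we have $\rho_N(m_N-t)\le C\rme^{tm_N/N}$.
\end{enumerate}
\end{prop}

By (a) and Theorem~\ref{t:known}(i), a statement which holds w.h.p.\ for the planted field, uniformly over each window of $u$, holds w.h.p.\ for $(H,\sigma_i)$. The same is true of tightness statements.

\begin{proof}
For $s\ge4$ let $\phi_s(x):=\log\max\{|s-x|,1\}$ and $T_s:=\Tr\phi_s(\sM)$. Since $\phi_s$ is $1$-Lipschitz, $T_s$ is a $\sqrt2$-Lipschitz function of standard Gaussian variables. Moreover $|\det(s-\sM)|\le\rme^{T_s}$, with equality on the event $\{\|\sM\|\le3\}$, which holds w.h.p. Gaussian concentration now gives
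\begin{equation}\label{e:det}
c\,\rme^{\bbE T_s}\le\bbE|\det(s-\sM)|\le\big(\bbE\,\rme^{2T_s}\big)^{1/2}\le C\rme^{\bbE T_s},
\end{equation}
uniformly in $s$. Part (a) follows from \eqref{e:KR}, Cauchy--Schwarz and Theorem~\ref{t:known}(ii).

For (b), tilt the measure by $\rme^{\beta H^\circ(y)}$. This shifts $H^\circ$ by $\beta\Gamma(y,\cdot)$. By \eqref{e:cov}, it shifts $\sM$ by a matrix of rank at most one and norm at most $2\beta p$, and hence changes $T_s$ by at most $2\beta p$. Together with \eqref{e:det} this yields
\[
\bbE\big[|\det(s_u-\sM)|\,\rme^{\beta H^{\sigma,u}(y)}\big]\le C\,\bbE|\det(s_u-\sM)|\ \bbE\,\rme^{\beta H^{\sigma,u}(y)} ,
\]
which we insert in \eqref{e:KR}.

For (c), note that $T_s$ is increasing in $s\ge4$ on $\{\|\sM\|\le3\}$. By concentration, $\bbE T_s\le\bbE T_{s'}+C$ for $4\le s\le s'$. Hence $\rho_N(m_N-t)\le C\rho_N(m_N)\exp\big((m_N^2-(m_N-t)^2)/(2N)\big)$, and $\rho_N(m_N)\le C$.
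\end{proof}

\section{The Trapping Landscape: Dominance of the Deepest Wells}\label{s:land}

The natural scale for the mass of a deep well is
\begin{equation}
z_N:=\int_{C_\sigma}\bbE\,\rme^{\beta H^{\sigma,m_N}}\rmd\mu .
\end{equation}
We show that all the relevant masses are of this order, and that finitely many wells carry nearly all of $G$.

\begin{prop}\label{p:land}
For each $i$, the sequences $\log(Z(C_i)/z_N)$ and $\log(Z/z_N)$ are tight. For each $\eps>0$ there is $M$ such that
\[
\liminf_{N\to\infty}\bbP\Big(\sum_{i\le M}w_i\ge1-\eps\Big)\ge1-\eps .
\]
\end{prop}

The proof uses three lemmas. Set $s_1:=1/(4\beta)$, $s_2:=\min\{1/(8b),(b-1)/(2b)\}$ and $E_N:=m_N/N=(1+o_p(1))\lambda$.

\subsection{The mass of one well}

\begin{lem}\label{l:ann}
We have $z_N=p^{(b-1/2+o_p(1))N}$, and
\[
\int_{B(\sigma,s_2)\setminus C_\sigma}\bbE\,\rme^{\beta H^{\sigma,m_N}}\rmd\mu\le C\rme^{-N}z_N .
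\]
\end{lem}

\begin{proof}
Write $s=D(\sigma,y)$ and $q=1-s/p$. Up to a common factor in $[N^{-1},N]$, the two quantities are the integrals over $[0,s_1]$ and $[s_1,s_2]$ of
\[
I(s):=\exp\big(\beta NE_Nq^p+\tfrac12\beta^2\Gamma(y,y)\big)\,(1-q^2)^{(N-3)/2}.
\]
For $s\le1$ we have $1-s\le q^p\le1-s/2$ and $s/p\le1-q^2\le2s/p$. Also $0\le\Gamma(y,y)\le2Ns^2$ by \eqref{e:covbd}.

Let $s_0:=1/(\beta E_N)$, so that $2s_0\le s_1$. On $[s_0,2s_0]$,
\[
I(s)\ge\rme^{N(\beta E_N-2)}(s_0/p)^{(N-3)/2},
\]
while on $[0,s_1]$ we have $I(s)\le\rme^{N(\beta E_N+1)}(2s_1/p)^{(N-3)/2}$. These two bounds give the first claim.

For $s\in[s_1,s_2]$ put $v:=s/s_0\ge E_N/4$. Then $\beta^2s^2=v\beta s/E_N\le2bs_2v\le v/4$, so
\[
I(s)\le\rme^{N(\beta E_N-v/4)}(2vs_0/p)^{(N-3)/2}.
\]
For large $p$ we have $2-v/4+\frac12\log(2v)\le-1$ for all such $v$. The second claim follows.
\end{proof}

\begin{lem}\label{l:tail}
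For the field $H^{\sigma,u}$, the variables $\log(Z(C_\sigma)/z_N)$ are tight, uniformly over $|u-m_N|\le L$.
\end{lem}

\begin{proof}
Moving $u$ within the window changes $\log Z(C_\sigma)$ by at most $\beta L$, so we take $u=m_N$. Then
\[
Y:=Z(C_\sigma)/z_N=\int\rme^{\beta H^\circ(y)-\beta^2\Gamma(y,y)/2}\,\nu(\rmd y),
\]
where $\nu$ is a probability measure on $C_\sigma\cap\{R(\cdot,\sigma)>0\}$ which is invariant under rotations fixing $\sigma$. In particular $\bbE Y=1$, which controls the upper tail.

For the lower tail we use an argument of Talagrand \cite{Ta}. Regard $Y$ as a function of the couplings $J$ of $H'$. By \eqref{e:covbd}, $\beta^2|\Gamma|\le Nt^2/8$ on the support of $\nu\otimes\nu$. Under this measure $t$ is the overlap of two independent uniform points on a sphere in $\bbR^{N-1}$. By \eqref{e:overlap},
\[
\bbE Y^2+\bbE|\nabla_JY|^2=\iint(1+\beta^2\Gamma)\rme^{\beta^2\Gamma}\rmd\nu\,\rmd\nu\le C .
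\]
By the Paley--Zygmund and Markov inequalities, the set $\mathcal J:=\{J:Y\ge\frac12,\ |\nabla_JY|\le C'\}$ has probability at least $c$ for a suitable $C'$. Since $\log Y$ is convex in $J$,
\[
\log Y(J)\ge-\log2-2C'\operatorname{dist}(J,\mathcal J).
\]
The distance on the right is tight by Gaussian concentration.
\end{proof}

\subsection{High points lie near critical points}

\begin{lem}\label{l:cover}
There is $\eps_0=\eps_0(b)\in(0,\frac12)$ such that, w.h.p., every $y$ with $H(y)\ge(1-\eps_0)\lambda N$ belongs to $B(\sigma,s_2)$ for some critical point $\sigma$ with $H(\sigma)\ge H(y)$.
\end{lem}

\begin{proof}
It suffices to exclude two points above the level $(1-\eps_0)\lambda N$ with $p(1-R(y,y'))=s_2$. Indeed, the maximum of $H$ over the cap $\{p(1-R(y,\cdot))\le s_2\}$ is then attained in its interior.

Choose $\eps_0$ so that $\gamma:=(1-2\eps_0)^2/(1+\rme^{-s_2/2})>\frac12$, and let $\eta:=\min\{\eps_0/3,\sqrt{s_2}/10\}$. Take a maximal $\eta\sqrt{N/p}$-separated subset of $S_N$. It has at most $(1+2\sqrt p/\eta)^N$ points. Apply Lemma~\ref{l:sup} with $r=\eta$ and $t=2\eta\lambda N$, and take a union bound. W.h.p., the value of $H$ at every point differs from its value at a nearest net point by at most $3\eta\lambda N\le\eps_0\lambda N$.

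A pair to be excluded thus produces net points $x,x'$ with $\sqrt{s_2N/p}\le|x-x'|\le2\sqrt{N/p}$ and $H(x)+H(x')\ge2(1-2\eps_0)\lambda N$. There are at most $(1+2\sqrt p/\eta)^N(1+4/\eta)^N$ pairs at such a distance. For each of them the sum has variance at most $2N(1+\rme^{-s_2/2})$, so it is this large with probability at most $p^{-\gamma N}$. Since $\gamma>\frac12$, the union bound tends to zero when $p$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:land}]
Tightness of $\log(Z(C_i)/z_N)$ follows from Lemma~\ref{l:tail} and Proposition~\ref{p:palm}(a).

Let $h:=(1-\eps_0)\lambda N$. Work on the event of Lemma~\ref{l:cover} and on $\{H(\sigma_1)\le m_N+L\}$. The mass outside the wells of the critical points with $H\ge m_N-L$ is at most $Z_1+Z_2+Z_3$, where, with sums over critical points,
\[
Z_1:=Z(\{H<h\}),\quad
Z_2:=\sum_{|H(\sigma)-m_N|\le L}Z\big(B(\sigma,s_2)\setminus C_\sigma\big),\quad
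Z_3:=\sum_{h\le H(\sigma)<m_N-L}Z\big(B(\sigma,s_2)\big).
\]
Since $h/N\le\beta$, a Chernoff bound and Lemma~\ref{l:ann} give
\[
\bbE Z_1\le\rme^{\beta h-h^2/(2N)}=p^{(b-1/2-(b-1)\eps_0-\eps_0^2/2)N}=o(z_N).
\]
Proposition~\ref{p:palm}(b) and Lemma~\ref{l:ann} give $\bbE Z_2\le C_L\rme^{-N}z_N$.

On $B(\sigma,s_2)$ we have $R^p\ge1-s_2$, so lowering $u$ by $t$ multiplies $\rme^{\beta H^{\sigma,u}}$ by at most $\rme^{-\beta(1-s_2)t}$. Also $\beta(1-s_2)\ge(b+1)\lambda/2\ge E_N+1$. Parts (b) and (c) of Proposition~\ref{p:palm} now yield
\[
\bbE Z_3\le Cz_N\int_L^\infty\rme^{(E_N-\beta(1-s_2))t}\rmd t\le C\rme^{-L}z_N ,
\]
with $C$ independent of $L$.

Since $Z\ge Z(C_1)$, the ratio $(Z_1+Z_2+Z_3)/Z$ tends to zero in probability as $N\to\infty$ and then $L\to\infty$. Theorem~\ref{t:known}(i) turns this into the second claim. That claim in turn shows that $Z/z_N$ is tight.
\end{proof}

\section{From a Well to the Bulk}\label{s:bulk}

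We now estimate the resistance between a well and the bulk, and show that a well is nearly equipotential. Rough estimates suffice here. For a small constant $\kappa\in(0,\frac1{10})$ put
\begin{equation}
\sV:=p^{N/2},\qquad \sQ:=p^{\kappa N},\qquad a:=\kappa\lambda/b,\qquad\text{so that }\ \rme^{\beta aN}=\sQ .
\end{equation}
We write $A\preccurlyeq B$ if $A\le\sQ^kB$ for an absolute constant $k$. Only finitely many such $k$ occur, and we take $\kappa$ so small that $\sQ^k\le\sV^{1/100}$ for all of them. Note that $\sQ\ge\rme^{C\beta N}$ for any absolute $C$ once $p$ is large.

\subsection{Defining the bulk}

Let $[x,y]$ be the shortest geodesic from $x$ to $y$. For a field $H$, let
\begin{equation}
\cG_H(a,\theta):=\Big\{x:\ \mu\big\{y:\min_{[x,y]}H<-aN\big\}\le\theta\Big\},\qquad \cG:=\cG_H(a,\tfrac14).
\end{equation}
We call $\cG$ the \emph{bulk}. When $\mu(\cG)\ge\frac12$, let $\ell(f)$ be the $\mu$-average of $f$ over $\cG$.

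Write $\cE(f,g):=\int\nabla f\cdot\nabla g\,\rme^{\beta H}\rmd\mu$ and $\cE(f):=\cE(f,f)$. This is an inner product on $H^1(S_N)$ modulo constants. Linear functionals which vanish on constants carry the dual inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. The \emph{potential} of such a functional $\Lambda$ is the function $g$ with $\ell(g)=0$ and $\cE(g,\cdot)=\Lambda$. Define
\begin{equation}
\Lambda_x:=\pi_x-\ell,\qquad r_x:=\|\Lambda_x\|^2,\qquad
\wt r_x:=\sup_f\frac{(\pi_x(f)-\med f)^2}{\cE(f)} .
\end{equation}
We write $\Lambda_i,r_i,\wt r_i$ when $x=\sigma_i$. By \eqref{e:cap}, $c_i=1/(Z\wt r_i)$.

\begin{prop}\label{p:well}
For each $i$, w.h.p.\ $\mu(\cG)\ge\frac12$ and the following hold.
\begin{enumerate}
\item[(a)] $\sV\preccurlyeq r_i\preccurlyeq\sV$ and $\wt r_i=(1+o(1))r_i$.
\item[(b)] For every $f$ there is a constant $\bar f$ such that $\int(f-\bar f)^2\rmd\nu\preccurlyeq\sV^{1-2b}\cE(f)$, both for $\nu=G(\,\cdot\,|C_i)$ and for $\nu=\pi_y$ with any $y\in C_i$.
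\end{enumerate}
\end{prop}

The first step is a deterministic Poincar\'e inequality.

\begin{lem}\label{l:poinc}
If $\mu(\cG)\ge\frac12$, then for all $f$,
\[
\int_\cG(f-\ell(f))^2\rmd\mu\preccurlyeq\cE(f),\qquad(\ell(f)-\med f)^2\preccurlyeq\cE(f).
\]
\end{lem}

\begin{proof}
We may take $f$ smooth. Call $(x,y)$ good if $H\ge-aN$ on $[x,y]$. Let $x\in\cG$. The points $y$ for which $(x,y)$ is good and $\med f$ lies between $f(x)$ and $f(y)$ have measure at least $\frac14$. Hence
\[
\int_\cG(f-\med f)^2\rmd\mu\le4\iint_{\rm good}(f(x)-f(y))^2\,\mu(\rmd x)\mu(\rmd y).
\]
Geodesics have length at most $\pi\sqrt N$. By rotation invariance, the point at a given fraction of $[x,y]$ has law $\mu$. So the right side is at most $4\pi^2N\int|\nabla f|^2\1_{\{H\ge-aN\}}\rmd\mu\le4\pi^2N\sQ\,\cE(f)$. Both claims follow.
\end{proof}

\subsection{The neighborhood of a planted well}

From here to the end of Section~\ref{s:orth}, unless we refer to the points $\sigma_i$, the point $\sigma$ is uniform on $S_N$ and independent of $H'$. The field is $H=H^{\sigma,u}=H'+\Phi$, with $|u-m_N|\le L$. Objects built from $H'$ carry a prime. Let $\delta=\delta(b,\kappa)\in(0,\kappa)$ be small and put $\varrho:=p^{\delta-1}$. With $R=R(\cdot,\sigma)$, define
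\begin{equation}
U:=\{|R|\ge1-2\varrho\},\qquad U_0:=\{|R|\ge1-\varrho\},\qquad A:=U\setminus U_0 .
\end{equation}
Fix an even function $\chi:S_N\to[0,1]$ which equals $1$ on $U_0$, vanishes outside $U$ and has $|\nabla\chi|\le1$. This is possible for large $N$. By \eqref{e:vol},
\begin{equation}\label{e:vols}
\mu(U)\preccurlyeq\sV^{-1},\qquad \mu(C_x)^{-1}\preccurlyeq\sV .
\end{equation}

\begin{lem}\label{l:good}
There is an event $\cA$ of probability $1-o(1)$, depending only on $(H',\sigma)$, on which:
\begin{enumerate}
\item[(a)] $|H'|\le aN$ on $U$;
\item[(b)] $\beta|\Phi|\le N|R|^3/10$ outside $U_0$;
\item[(c)] $U\subset\cG'$, $\ A\cup C_\sigma\subset\cG$, and $\mu\big((\cG\cap\cG')\setminus U\big)\ge\frac12$;
\item[(d)] $\sQ^{-3}\sV^{2b}\le\rme^{\beta H}\le\sQ^3\sV^{2b}$ on $B(\sigma,1/\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cG_0:=\cG_{H'}(a/2,\frac18)\subset\cG'$. Fix $\sigma$, and fix $y$ with $|R(y,\sigma)|\le\frac1{10}$. The geodesics $[x,y]$ with $x\in U$ lie within distance $C\sqrt{\varrho N}$ of $[\sigma,y]\cup[-\sigma,y]$, with $C$ absolute. Their union is covered by $C\sqrt p$ balls of radius $Cp^{\delta/2}\sqrt{N/p}$. By Lemma~\ref{l:sup}, w.h.p.\ $|H'|\le C\sqrt\delta\,\lambda N$ on this union, with $C$ still absolute. We choose $\delta$ so that this bound is at most $aN/2$.

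Integrating over $y$ and using Markov's inequality, we find that w.h.p.\ $U\subset\cG_0$. In particular $\bbE\mu(\cG_0)=\bbP(\sigma\in\cG_0)\to1$. Since $\nabla H'(\sigma)$ is a Gaussian vector with covariance $p$ times the identity, the event
\[
\cA:=\big\{|H'|\le aN\text{ on }U,\ \ U\subset\cG_0,\ \ \mu(\cG_0)\ge\tfrac34,\ \ |\nabla H'(\sigma)|\le2\sqrt{pN}\big\}
\]
holds w.h.p. Assume it from now on.

By \eqref{e:plant}, $|\Phi|\le pN|R|^{p-1}$. For large $p$ we have $\beta p(1-\varrho/2)^{p-4}\le\frac1{10}$, so the bound in (b) holds on the larger set $\{|R|\le1-\varrho/2\}$. The gradient term of $\Phi$ is at most $2N\sqrt{p(1-R^2)}\,|R|^{p-1}\le2N$ in absolute value. Since $u\ge H'(\sigma)$, we conclude that
\begin{equation}\label{e:philow}
\Phi\ge-2N\qquad\text{on }\{R\ge-1+\varrho/2\}.
\end{equation}
On $B(\sigma,1/\beta)$ we have $R^p\ge1-1/\beta$, and so $|H-u|\le2aN+u/\beta+2N$ there. Since $\beta u=(b+o_p(1))N\log p$, this gives (d).

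For (c), take $x\in\cG_0$ with $R(x,\sigma)\ge-1+\varrho$. All points $y$ outside a set of measure $o(1)$ have overlap at most $N^{-1/3}$ in absolute value with both $x$ and $\sigma$. For such $y$, the geodesic $[x,y]$ stays in $\{R\ge-1+\varrho/2\}$. By \eqref{e:philow} and $a\ge4$, if $H'\ge-aN/2$ on this geodesic then $H\ge-aN$ on it. Hence $x\in\cG$. This proves (c), where for even $p$ we also use the symmetry of $\cG$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:well}]
By Proposition~\ref{p:palm}(a), it is enough to prove the claims for the planted field on $\cA$, with $\sigma$ in place of $\sigma_i$.

Since $C_\sigma\subset\cG$, Lemma~\ref{l:poinc} and \eqref{e:vols} give $\Lambda_\sigma(f)^2\preccurlyeq\sV\cE(f)$. On the shell $A$ we have $\rme^{\beta H}\preccurlyeq1$, so $\cE(\chi)\preccurlyeq\sV^{-1}$. Also $\Lambda_\sigma(\chi)\ge1-2\mu(U)\ge\frac12$. Thus $\sV\preccurlyeq r_\sigma\preccurlyeq\sV$. By Lemma~\ref{l:poinc}, $|\sqrt{\wt r_\sigma}-\sqrt{r_\sigma}|\preccurlyeq1$, which completes the proof of (a).

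For (b), let $W:=B(\sigma,1/\beta)$ and let $\bar f$ be the $\mu$-average of $f$ over $W$. By \eqref{e:neumann} and Lemma~\ref{l:good}(d),
\[
\int_W(f-\bar f)^2\rmd\mu\le2\int_W|\nabla f|^2\rmd\mu\preccurlyeq\sV^{-2b}\cE(f).
\]
Each measure $\nu$ in (b) is supported in $W$, by the triangle inequality. Its density with respect to $\mu$ is $\preccurlyeq\sV$, by \eqref{e:vols} and Lemma~\ref{l:good}(d).
\end{proof}

\section{Trap Hopping: Orthogonality of the Currents}\label{s:orth}

This section shows that the currents flowing from different wells into the bulk are asymptotically orthogonal. This is the statement that the network of wells is a star.

\begin{prop}\label{p:orth}
For $i\ne j$, $\ \langle\Lambda_i,\Lambda_j\rangle/\sqrt{r_ir_j}\to0$ in probability.
\end{prop}

For $\eta\in(0,1)$, call a point $y$ \emph{linked} to $\sigma$ if
\begin{equation}
C_y\cap U=\emptyset,\qquad r_y\ge\sV^{1/2},\qquad|\langle\Lambda_y,\Lambda_\sigma\rangle|>\eta\sqrt{r_yr_\sigma}\,.
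\end{equation}
The set of such points is denoted by $\mathcal B_\eta=\mathcal B_\eta(H,\sigma)$. We first show that a given point is unlikely to be linked to a planted well, and then that $\mathcal B_\eta$ has small Gibbs measure.

\subsection{Averaging over the planted well}

Let $\bbP_\sigma$ and $\bbE_\sigma$ refer to the randomness of $\sigma$ alone, with $H'$ fixed.

\begin{lem}\label{l:key}
There is a deterministic sequence $\theta_N\to0$ such that, for every $\eta\in(0,1)$, all large $N$, every $H'$ and every $y\in S_N$,
\[
\bbP_\sigma\big(\cA\cap\{y\in\mathcal B_\eta\}\big)\le25\,\theta_N/\eta^2 .
\]
\end{lem}

\begin{proof}
We may assume that $\mu(\cG')\ge\frac12$, since otherwise $\cA$ fails. Let $g$ be the potential of $\Lambda'_y=\pi_y-\ell'$ in the field $H'$, and let $r':=\cE'(g)=\pi_y(g)$. The essential point is that $g$ does not depend on $\sigma$. Define
\[
\nu:=\frac{|\nabla g|^2\rme^{\beta H'}\rmd\mu}{r'},\qquad
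\|f\|_A^2:=\int_A\big(|\nabla f|^2+f^2\big)\rmd\mu,
\]
so that $\nu$ is a probability measure, and set
\[
\Theta:=\int_{U^{\rm c}}\big(\rme^{\beta|\Phi|}-1\big)\rmd\nu+\sV^{1/2}\,\frac{\|g\|_A^2}{r'} .
\]

\emph{Step 1: $\Theta$ is small on average.} On $\cA$, the first term of $\Theta$ is at most $\int(\rme^{N|R(x,\sigma)|^3/10}-1)\,\nu(\rmd x)$. The $\bbE_\sigma$-mean of the integrand does not depend on $x$, and it tends to zero by \eqref{e:cubic}. Next, on $\cA$ the shell $A$ lies in $\cG'\cap\{H'\ge-aN\}$. Every point belongs to $U$ with probability $\mu(U)$. By Lemma~\ref{l:poinc} and \eqref{e:vols},
\[
\bbE_\sigma\big[\1_\cA\|g\|_A^2\big]\le\mu(U)\int\big(|\nabla g|^2\1_{\{H'\ge-aN\}}+g^2\1_{\cG'}\big)\rmd\mu\preccurlyeq\sV^{-1}r' .
\]
Therefore $\bbE_\sigma[\1_\cA\Theta]\le\theta_N$ for a deterministic sequence $\theta_N\to0$. By Markov's inequality, it remains to prove that $y$ is not linked on $\cA\cap\{\Theta<\eta^2/25\}$. Assume this event, and assume that $C_y\cap U=\emptyset$ and $r_y\ge\sV^{1/2}$.

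\emph{Step 2: cutting off near $\pm\sigma$.} Let $\varphi$ be the potential of $\Lambda_\sigma$ in the field $H$, so that $\cE(\varphi)=r_\sigma$. Put $\wt g:=(1-\chi)g$ and $\wt\varphi:=(1-\chi)\varphi$. By Lemma~\ref{l:good}, we have $\rme^{\beta|H|},\rme^{\beta|H'|}\preccurlyeq1$ on $A$, and $\rme^{\beta|\Phi|}\preccurlyeq1$ outside $U_0$. Since $A\subset\cG$, Lemma~\ref{l:poinc} gives $\|\varphi\|_A^2\preccurlyeq r_\sigma$. Splitting the integrals between $U^{\rm c}$ and $A$, we obtain
\begin{equation}\label{e:tilde}
\cE'(\wt\varphi)\preccurlyeq r_\sigma,\qquad\cE(\wt g)\le(1+2\Theta)\,r'\le3r' .
\end{equation}

The set $(\cG\cap\cG')\setminus U$ has measure at least $\frac12$, and $\wt\varphi=\varphi$ on it. By Lemma~\ref{l:poinc} for $H$ and for $H'$, both $\varphi$ and $\wt\varphi-\ell'(\wt\varphi)$ have squared $L^2(\mu)$-norm $\preccurlyeq r_\sigma$ on this set. The same reasoning applies to $g$, with the two fields exchanged. Hence
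\begin{equation}\label{e:hub}
|\ell'(\wt\varphi)|\le\sV^{1/100}\sqrt{r_\sigma},\qquad|\ell(\wt g)|\le\sV^{1/100}\sqrt{r'} .
\end{equation}
As $C_y$ avoids $U$, we have $\Lambda_y(\wt g)=r'-\ell(\wt g)$. By \eqref{e:tilde} this is at most $\sqrt{3r_yr'}$. With \eqref{e:hub} we get
\begin{equation}\label{e:rprime}
\sqrt{r'}\le\sqrt{3r_y}+\sV^{1/100}\le2\sqrt{r_y}.
\end{equation}

\emph{Step 3: comparing the two fields.} The definition of $g$ gives
\[
\langle\Lambda_y,\Lambda_\sigma\rangle=\pi_y(\varphi)=\pi_y(\wt\varphi)=\cE'(g,\wt\varphi)+\ell'(\wt\varphi).
\]
Since $\wt g$ vanishes on $C_\sigma$, the definition of $\varphi$ gives $\cE(\wt g,\varphi)=-\ell(\wt g)$. Therefore
\begin{equation}\label{e:identity}
\langle\Lambda_y,\Lambda_\sigma\rangle=\big[\cE'(g,\wt\varphi)-\cE(\wt g,\varphi)\big]+\ell'(\wt\varphi)-\ell(\wt g).
\end{equation}
Both integrands in the bracket vanish on $U_0$. The contribution of $U^{\rm c}$ is
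\[
\int_{U^{\rm c}}\big(\rme^{\beta H'/2}\nabla g\big)\cdot\big(\rme^{\beta H/2}\nabla\varphi\big)\,\big(\rme^{-\beta\Phi/2}-\rme^{\beta\Phi/2}\big)\,\rmd\mu .
\]
By Cauchy--Schwarz and $(\rme^{s/2}-\rme^{-s/2})^2\le\rme^{|s|}-1$, its absolute value is at most $\sqrt{\Theta r'r_\sigma}$. The contribution of $A$ is $\preccurlyeq\|g\|_A\|\varphi\|_A\preccurlyeq\sV^{-1/4}\sqrt{\Theta r'r_\sigma}$, so it obeys the same bound.

We insert \eqref{e:hub} and \eqref{e:rprime} in \eqref{e:identity}, and recall from Section~\ref{s:bulk} that $r_\sigma\ge\sV^{1/2}$ on $\cA$. The result is
\[
|\langle\Lambda_y,\Lambda_\sigma\rangle|\le\big(4\sqrt\Theta+3\sV^{-1/5}\big)\sqrt{r_yr_\sigma}.
\]
For large $N$ the prefactor is less than $\eta$, so $y$ is not linked.
\end{proof}

\subsection{From one point to the Gibbs measure}

\begin{lem}\label{l:gibbs}
For each $\eta\in(0,1)$, $\ G(\mathcal B_\eta)\to0$ in probability for the planted field, uniformly over $|u-m_N|\le L$.
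\end{lem}

\begin{proof}
The Gibbs measure $G'$ does not depend on $\sigma$, and $\mathcal B_\eta\subset U^{\rm c}$. By Cauchy--Schwarz, Lemma~\ref{l:good}(b), \eqref{e:cubic} and Lemma~\ref{l:key},
\[
\bbE_\sigma\Big[\1_\cA\frac{Z(\mathcal B_\eta)}{Z'}\Big]
=\int\bbE_\sigma\big[\1_\cA\1_{\{y\in\mathcal B_\eta\}}\rme^{\beta\Phi(y)}\big]G'(\rmd y)\le C\sqrt{\theta_N}/\eta .
\]
On the other hand,
\[
\frac Z{Z'}\ge\int_{U^{\rm c}}\rme^{\beta\Phi}\rmd G'\ge1-G'(U)-\int_{U^{\rm c}}\big(\rme^{\beta|\Phi|}-1\big)\rmd G' .
\]
Restricted to $\cA$, the last two terms have $\bbE_\sigma$-mean $o(1)$, as in Step 1 above. Hence $Z\ge Z'/2$ w.h.p., and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:orth}]
Fix $\eta\in(0,1)$. By Lemma~\ref{l:gibbs} and Proposition~\ref{p:palm}(a), $G(\mathcal B_\eta(H,\sigma_i))\to0$ in probability. By Proposition~\ref{p:land}, $1/w_j$ is tight. So w.h.p.\ some $y\in C_j$ is not linked to $\sigma_i$.

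By Theorem~\ref{t:known}(iii), w.h.p.\ $C_y$ is disjoint from the set $U$ attached to $\sigma_i$. By Proposition~\ref{p:well}, $\|\Lambda_y-\Lambda_j\|^2\preccurlyeq\sV^{1-2b}$, which is $o(r_j)$. In particular $r_y=(1+o(1))r_j\ge\sV^{1/2}$. So it is the third condition in the definition of a linked point that fails, and
\[
|\langle\Lambda_j,\Lambda_i\rangle|\le(\eta+o(1))\sqrt{r_ir_j}.\qedhere
\]
\end{proof}

\section{Conclusion of the Proof}\label{s:final}

We first turn Proposition~\ref{p:orth} into a comparison of the resolvents of $X$ and $K^M$, and then deduce both theorems.

\subsection{Closeness of the resolvents}

Fix $M$ and let $\mathbf L$ be the generator of $K^M$. W.h.p.\ the wells $C_1,\dots,C_M$ are disjoint. For $v\in\bbR^M$ put $\mathsf Jv:=\sum_{i\le M}v_i\1_{C_i}$, and let $\eps_M:=1-\sum_{i\le M}w_i$. In this section $\|\cdot\|$ is the norm of $L^2(G)$, so $\|\mathsf Jv\|^2=\sum_iw_iv_i^2$.

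\begin{prop}\label{p:res}
There are $\zeta_N\to0$ in probability such that, for all $t>0$ and $h\in[-1,1]^M$,
\[
\big\|(1-t\cL)^{-1}\mathsf Jh-\mathsf J(1-t\mathbf L)^{-1}h\big\|\le4(\eps_M+\zeta_N)^{1/4}.
\]
\end{prop}

\begin{proof}
Let $\Lambda_i^G:=G(\,\cdot\,|C_i)-\ell$. By Proposition~\ref{p:well}, the dual norm of $\Lambda_i^G-\Lambda_i$ is $o(\sqrt{r_i})$. By Proposition~\ref{p:orth}, the Gram matrix $\mathsf A$ of $(\Lambda_i^G)_{i\le M}$ therefore equals $(1+o(1))\operatorname{diag}(r_i)$ in the sense of quadratic forms. Here and below, $o(1)$ is in probability.

The least value of $\cE(f)$ under the constraints $\Lambda_i^G(f)=\alpha_i$ is $\alpha^{\mathsf T}\mathsf A^{-1}\alpha$. Take $\alpha_i=v_i-\bar v$ and minimize over the free constant $\bar v=\ell(f)$. Since $c_i=(1+o(1))/(Zr_i)$, we obtain, uniformly in $v$,
\begin{equation}\label{e:trace}
\min\Big\{\int|\nabla f|^2\rmd G:\ G(f|C_i)=v_i\text{ for }i\le M\Big\}=(1+o(1))\,\mathbf E(v).
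\end{equation}
If $v\in[-1,1]^M$, the minimizer $f_v$ has $\cE(f_v)\le2Z\sum_{i\le M}c_i\preccurlyeq\sV^{-1}$. Proposition~\ref{p:well}(b) then gives $\sum_i\int_{C_i}(f_v-v_i)^2\rmd G=o(1)$. Let $\zeta_N$ bound this sum and the relative error in \eqref{e:trace}. Put $\eta:=\eps_M+\zeta_N$. We may assume that $\eta\le1$.

The function $f^*:=(1-t\cL)^{-1}\mathsf Jh$ and the vector $v:=(1-t\mathbf L)^{-1}h\in[-1,1]^M$ are the minimizers of
\[
F(f):=\|f-\mathsf Jh\|^2+t\int|\nabla f|^2\rmd G
\qquad\text{and}\qquad
\mathbf F(v'):=\|\mathsf Jv'-\mathsf Jh\|^2+t\,\mathbf E(v').
\]
Note that $\mathbf F(v)\le\mathbf F(0)\le1$. Jensen's inequality in each well and \eqref{e:trace} give $F(f^*)\ge\mathbf F(v)-\zeta_N$.

Let $\hat f$ be $f_v$ truncated to $[-1,1]$. Truncation does not increase the energy, and $\|\hat f-\mathsf Jv\|^2\le\eta$. Thus $F(\hat f)\le\mathbf F(v)+2\sqrt\eta+\eta+\zeta_N$. Since $F$ is quadratic with minimizer $f^*$,
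\[
\|\hat f-f^*\|^2\le F(\hat f)-F(f^*)\le5\sqrt\eta .
\]
The claim follows from the triangle inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{t:A}}

Both resolvents in Proposition~\ref{p:res} are self-adjoint, have spectrum in $[0,1]$, and preserve the bound $|h|\le1$. Iterating the proposition compares their $n$-th powers, with an error $n$ times larger. Now $\rme^{t\cL}=\psi((1-t\cL)^{-1})$, and likewise for $\mathbf L$, where $\psi(s):=\rme^{1-1/s}$ extends continuously to $[0,1]$. Approximate $\psi$ uniformly by polynomials. We obtain a universal function $\omega$, with $\omega(s)\to0$ as $s\downarrow0$, such that
\begin{equation}\label{e:semi}
\sup_{t\ge0}\ \sup_{h\in[-1,1]^M}\big\|\rme^{t\cL}\mathsf Jh-\mathsf J\rme^{t\mathbf L}h\big\|\le\omega(\eps_M+\zeta_N).
\end{equation}

Multiplication by $\1_{C_i}$ corresponds under $\mathsf J$ to multiplication by $\1_{\{i\}}$. We order the times, use the Markov property and apply \eqref{e:semi} repeatedly. This shows that the two laws in Theorem~\ref{t:A} give each point of $\{1,\dots,M\}^k$ masses which differ by at most $k\,\omega(\eps_M+\zeta_N)+\eps_M$.

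Let $M_0\le M$ and suppose that $\eps_{M_0}\le\frac12$. By stationarity, each law gives mass at most $2k\eps_{M_0}$ to the complement of $\{1,\dots,M_0\}^k$. Uniformly in the times, the total variation distance is therefore at most
\[
M_0^k\big(k\,\omega(\eps_M+\zeta_N)+\eps_M\big)+4k\eps_{M_0}.
\]
By Proposition~\ref{p:land}, this tends to zero in probability as $N\to\infty$, then $M\to\infty$, and finally $M_0\to\infty$.\qed

\subsection{Proof of Theorem~\ref{t:B}}

By definition, $\tau_i=Z(C_i)\,\wt r_i$. Changing the field by at most $s$ in the uniform norm changes $\log\wt r_\sigma$ by at most $\beta s$. The centered planted field satisfies $\Gamma(y,y)\le N$. Hence, for $H^{\sigma,m_N}$ with $\sigma$ fixed, $\log\wt r_\sigma$ is a $\beta\sqrt N$-Lipschitz function of the couplings. Let $\log\bar r_N$ be its median.

Gaussian concentration shows that $N^{-1/2}\log(\wt r_\sigma/\bar r_N)$ is tight, uniformly over $|u-m_N|\le L$. By Proposition~\ref{p:palm}(a), $N^{-1/2}\log(\wt r_i/\bar r_N)$ is tight as well. Proposition~\ref{p:land} then gives the tightness claim with $t_N:=z_N\bar r_N$.

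The proof of Proposition~\ref{p:well}(a) shows that $\sV\preccurlyeq\bar r_N\preccurlyeq\sV$. With Lemma~\ref{l:ann}, this gives
\[
\frac{\log t_N}N=\big(b+O(\kappa)+o_p(1)\big)\log p ,
\]
with an absolute constant in $O(\kappa)$. Since $\beta E_0=(b+o_p(1))\log p$, it remains to take $\kappa$ small depending on $\eta$, and then $p$ large.\qed

\appendix
\section{Gaussian and Geometric Estimates on the Sphere}\label{s:app}

For fixed $x$ and uniform $y$, the overlap $R=R(x,y)$ has density proportional to $(1-R^2)^{(N-3)/2}$. Two consequences are used above. First, for absolute constants $c,C$, fixed $s\in(0,p]$ and large $N$,
\begin{equation}\label{e:vol}
(cs/p)^{N/2}\le\mu(B(x,s))\le(Cs/p)^{N/2}.
\end{equation}
Second, the density of $\sqrt NR$ satisfies
\begin{equation}\label{e:overlap}
\bbP(\sqrt NR\in\rmd\xi)\le C\rme^{-\xi^2/4}\rmd\xi ,
\end{equation}
and the same bound holds for the overlap on a sphere of one dimension less. Since $N|R|^3\le NR^2$, dominated convergence gives
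\begin{equation}\label{e:cubic}
\bbE\,\rme^{N|R|^3/10}\longrightarrow1,\qquad\sup_N\bbE\,\rme^{N|R|^3/5}<\infty .
\end{equation}

A cap $W$ smaller than a hemisphere has convex boundary, and the Ricci curvature of $S_N$ is $(N-2)/N\ge\frac12$. The Lichnerowicz bound for the first Neumann eigenvalue \cite{Es} gives
\begin{equation}\label{e:neumann}
\int_W(f-\bar f)^2\rmd\mu\le2\int_W|\nabla f|^2\rmd\mu ,
\end{equation}
where $\bar f$ is the average of $f$ over $W$. For even $f$ the same inequality holds on $W\cup(-W)$.

\begin{lem}\label{l:sup}
There is an absolute constant $C_0$ such that for all $x\in S_N$ and $r,t>0$,
\[
\bbP\Big(\sup_{|y-x|\le r\sqrt{N/p}}|H(y)-H(x)|>C_0N\min\big\{r,\sqrt{\log(2+r)}\big\}+t\Big)\le2\exp\Big(-\frac{t^2}{2N\min\{r,2\}^2}\Big).
\]
\end{lem}

\begin{proof}
We have $\bbE(H(y)-H(y'))^2=2N(1-R(y,y')^p)\le\min\{p|y-y'|^2,4N\}$. In the canonical metric of $H$, the set in question can therefore be covered by $(1+2r/s)^N$ balls of radius $s\sqrt N$. Dudley's bound \cite{AT} shows that the mean of the supremum is at most an absolute constant times
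\[
N\int_0^{\min\{r,2\}}\sqrt{\log(1+2r/s)}\,\rmd s ,
\]
which is of the stated order. The Borell--TIS inequality \cite{AT} gives the tail.
\end{proof}

\end{document}
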